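\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title{Approximate steepness and the asymptotic phase\\ of fronts in arbitrary media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a reaction-diffusion front in a cylinder retains only one number from a steep initial condition: a shift in time. The reaction may depend on space in an arbitrary measurable way, and may be monostable, ignition, bistable, or a mixture of these. We assume only that it is Lipschitz in $u$ and that the state $1$ is uniformly stable and uniformly invading. For any two invading solutions that initially vanish far to the right, the difference of the arrival times converges, and the shifted solutions converge to each other at and behind the front. For monostable reactions, with or without the Fisher-KPP property, the convergence is uniform. We also show that every front that increases in time is stable, with an asymptotic phase. We do not assume that there is a traveling wave, a spreading speed, or a bound on the front width, and in general there is none. The proof treats pulled, pushed and pushmi-pullyu fronts at once. It replaces the intersection number by a steepness inequality that holds in cylinders up to a constant independent of time.
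\end{abstract}

\section{Introduction}

This paper concerns the large time behavior of the solutions $0\le u\le1$ to
\be\label{e.rde}
u_t=\Delta u+f(z,u),\qquad z=(x,y)\in\Omega=\R\times\omega .
\ee
The cross-section $\omega$ is a smooth bounded domain, with the Neumann condition on $\partial\Omega$, or a flat torus, or a point, in which case $\Omega$ is the line. The reaction is measurable in $z$, and there are $K,\gamma>0$ and $\delta_0\in(0,1)$ such that
\be\label{H1}
f(z,0)=f(z,1)=0,\qquad |f(z,v)-f(z,u)|\le K|v-u|,
\ee
and
\be\label{H2}
f(z,v)-f(z,u)\le-\gamma(v-u)\qquad\text{for }1-\delta_0\le u\le v\le1 .
\ee
We also ask that invasion cannot be blocked. That is, there are $R_0,c_0,t_0>0$ such that, for every $a\in\R$, the solution starting from $(1-\delta_0)\one(|x-a|\le R_0)$ satisfies
\be\label{H3}
u(t,z)\ge1-\delta_0\qquad\text{for }t\ge t_0\text{ and }|x-a|\le c_0t .
\ee
After decreasing $\delta_0$, this holds whenever $f(z,u)\ge f_0(u)$ for a homogeneous reaction $f_0$ that is positive just below $u=1$ and has $\int_s^1f_0>0$ for all $s\in[0,1)$; see \cite{AW,DP,FM}. For instance, $f_0$ may be monostable, of ignition type, or bistable with a positive integral.

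Assumptions \eqref{H1}--\eqref{H3} are in force throughout. There is no periodicity or stationarity in $z$, and no further condition at $u=0$. We call a solution \emph{invading} if it tends to $1$ locally uniformly as $t\to\infty$. Our goal is to show that the front of an invading solution depends on a steep initial condition only through a time shift. We begin with what is known.

\subsubsection*{Convergence to a single wave}

Let $f=f(u)$ be monostable and $\Omega=\R$. The steepness argument of Kolmogorov, Petrovskii and Piskunov \cite{KPP} shows that the solution starting from a step function approaches the minimal speed wave in some frame $x=m(t)$. Much later work has established expansions
\be\label{e.m}
m(t)=c_*t-\frac{r}{\lambda_*}\log t+x_0+o(1),
\ee
where $c_*$ and $\lambda_*$ are the speed and the decay rate of the wave. One has $r=0$ for pushed fronts \cite{FM,Rothe} and $r=3/2$ for Fisher-KPP fronts \cite{Bramson,NRR}. An, Henderson and Ryzhik \cite{AHR} developed a quantitative form of steepness and proved \eqref{e.m} for a class of reactions beyond the Fisher-KPP range, up to the pushmi-pullyu threshold, where $r=1/2$. See also \cite{AS,Giletti}.

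In each regime, the initial condition enters \eqref{e.m} only through $x_0$. Thus, any two solutions covered by these results obey
\be\label{e.unif}
\lim_{t\to\infty}\ \sup_{x\ge0}|u(t,z)-v(t+\tau,z)|=0\qquad\text{for some }\tau\in\R .
\ee
In the works above, \eqref{e.unif} is a by-product of the computation of $m(t)$, which uses a different method in each regime. The statement itself mentions neither the wave nor its position, and makes sense in every medium.

\subsubsection*{Fronts in heterogeneous media}

On the line, the steepness argument extends to periodic media \cite{DGM}. Without periodicity, the usual substitute for a wave is a transition front, an entire solution whose interface has bounded width \cite{BH}. For ignition reactions, such a front exists and attracts steep data \cite{MNRR,MRS,NR}. The closest results to ours are due to Zlato\v s. He proved this for general ignition reactions in cylinders, under a non-vanishing condition \cite{Z1}, and for mixed bistable-ignition reactions on the line, under a quantitative condition \cite{Z2}. These convergence results require $f$ to be non-increasing near $u=0$, and rest on a uniform bound for the front width.

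That approach is not available for general monostable reactions. Even in the Fisher-KPP class on the line, there may be no transition front \cite{NRRZ} and no spreading speed \cite{GGN}, and the width of the interface may be unbounded in a random medium \cite{CDS}. Nadin \cite{Nadin} used steepness to construct critical waves in general one-dimensional media; a related result for branching diffusions is in \cite{LS}. However, the logarithm in \eqref{e.m} shows that steep solutions need not stay near any fixed time shift of such a wave. The stability theorems for monostable fronts that we know of use periodicity \cite{HR} or the Fisher-KPP structure \cite{Shen}. In a cylinder there is a further difficulty, since the intersection number is no longer available.

\subsection{Main results}

\subsubsection*{The asymptotic phase}

Fix $\delta\in(0,\delta_1]$, where $\delta_1>0$ depends only on $f$ and $\omega$ and is given by Lemma~\ref{l.behind}. We locate the front by its \emph{arrival time}
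\[
T_u(z)=\inf\{t\ge1:\ u(t,z)\ge1-\delta\}.
\]
All limits as $x\to+\infty$ are understood to be uniform in $y$. We say that $u$ \emph{has no terrace} if it remains small until shortly before that time:
\be\label{e.nt}
\lim_{M\to\infty}\ \limsup_{x\to+\infty}\ \sup_{1\le t\le T_u(z)-M}u(t,z)=0 .
\ee
We call $f$ \emph{monostable} if $\inf_zf(z,u)>0$ for each $u\in(0,1)$. In that case, \eqref{H3} is automatic.

\begin{thm}\label{t.main}
Let $u$ and $v$ be invading solutions to \eqref{e.rde} whose initial conditions vanish for all large $x$.

\noindent(i) There is $\tau\in\R$ such that
\be\label{e.arr}
\lim_{x\to+\infty}\big(T_v(z)-T_u(z)\big)=\tau
\ee
and, for every $M>0$,
\be\label{e.prof}
\lim_{x\to+\infty}\ \sup_{t\ge T_u(z)-M}|u(t,z)-v(t+\tau,z)|=0 .
\ee
(ii) If $f$ is monostable, or, more generally, if one of the two solutions has no terrace, then the uniform convergence \eqref{e.unif} holds with this $\tau$.
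\end{thm}

The theorem covers both compactly supported and step-like data. As far as we know, for heterogeneous monostable reactions outside the Fisher-KPP class it is new even on the line. Condition \eqref{e.nt} also holds for every solution of bounded width, by Lemma~\ref{l.behind}.

Some assumption is needed in (ii). Let $f(u)$ be bistable on $[0,1/2]$ and on $[1/2,1]$, with respective wave speeds $c'>c''>0$. A step-like solution $u$ on the line splits into two waves \cite{FM}. For $v(t,x)=u(t,x+1)$, the lower wave is delayed by $1/c'$ and the upper one by $1/c''$. Hence (i) holds with $\tau=1/c''$, while \eqref{e.unif} fails.

\subsubsection*{Stability of monotone fronts}

The same proof gives the stability of every front that increases in time, whatever its speed, decay rate or width. The perturbation may be large behind and near the front, and has to be small only as $x\to+\infty$.

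\begin{thm}\label{t.stab}
Let $U$ be an entire solution to \eqref{e.rde} that is non-decreasing in $t$. Suppose that $U\to0$ as $t\to-\infty$ and $U\to1$ as $t\to+\infty$, locally uniformly, and that $U(0,z)\to0$ as $x\to+\infty$. Let $u$ be an invading solution such that, for each $\eta>0$,
\be\label{e.tail0}
U(-\eta,z)\le u(0,z)\le U(\eta,z)\qquad\text{for all large }x .
\ee
Then both conclusions of Theorem~\ref{t.main} hold with $v=U$.
\end{thm}

If $U_t/U$ has a positive lower bound for $|t|\le1$ and large $x$, then \eqref{e.tail0} follows from the familiar condition $u(0,z)/U(0,z)\to1$ as $x\to+\infty$. If $U$ is a transition front, then it has no terrace and the convergence is uniform.

\subsubsection*{Homogeneous, periodic and random media}

We mention three immediate consequences. First, an expansion \eqref{e.m} that is known for the step function holds for all invading solutions that initially vanish on the right. In particular, the positivity of the initial shape defect function can be dropped from the reaction-diffusion theorem of \cite{AHR}, as its authors expected.

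Second, if $f$ is $L$-periodic in $x$, we may take $v(t,x,y)=u(t,x+L,y)$. Then \eqref{e.prof} says that all limits of $u$ along its front are pulsating, with the same period $\tau$.

Third, let $f$ be random, with a law invariant under $x\mapsto x+1$ and deterministic constants in \eqref{H1}--\eqref{H3}. Let $T^a$ be the arrival time of the solution starting from $(1-\delta_0)\one(x\le a)$. The difference $T^{-1}(z)-T^0(z)$ is bounded, by \eqref{H3}, and converges almost surely, by \eqref{e.arr}. By stationarity, its mean is $\mathbb E[T^0(x+1,y)-T^0(x,y)]$. Thus, the mean time to cross one cell converges as $x\to+\infty$, with no averaging over cells.

The theorems give no rate of convergence, and we do not treat advection or variable diffusion. Our proof uses the product structure of the heat kernel of $\Omega$.

\subsection{Key elements of the proofs}

\subsubsection*{Approximate steepness}

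Let $P$ be the fundamental solution of $\partial_t-\Delta-c(t,z)$ with $c$ bounded. On the line, the preservation of steepness reflects the inequality
\be\label{e.steep}
P(t,z_1;s,z_2')\,P(t,z_2;s,z_1')\le H\,P(t,z_1;s,z_1')\,P(t,z_2;s,z_2'),
\qquad x_1\le x_2,\quad x_1'\le x_2',
\ee
with $H=1$, which goes back to Karlin and McGregor \cite{KM}. In a cylinder, two paths can pass each other without meeting, and the inequality fails with $H=1$. We show that it holds for all $t\ge s+1$ with a larger constant that does not grow in time. The size of $H$ turns out to be irrelevant.

\subsubsection*{The linearized problem}

Suppose that $U$ is a solution with $U_t>0$, and that $\psi$ solves the equation linearized at $U$. The ratio $\psi/U_t$ is the local time shift produced by the perturbation $\psi$. We prove that this ratio converges along the front.

Its value at a point is an average of its earlier values, and we think of the averaging measure as the law of an ancestor of that point, in the spirit of \cite{GGHR}. Because the state $1$ is stable, the ancestors of a very late front point are unlikely to lie far behind the front. Suppose that, at some early time, they lie to the left of the ancestors of an intermediate front point. Then the two ancestral lines must cross, and \eqref{e.steep} lets us exchange them at a bounded cost. This forces the two lines to carry the same time shift. We never ask whether the ancestors stay near the front or drift far ahead of it, so the distinction between pushed and pulled fronts does not arise.

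\subsubsection*{Monotonicity in time}

To return to the nonlinear problem, we show that $u$ is uniformly close, on a right half-cylinder and for all large times, to a solution that increases in time. We then join two increasing solutions by a path of increasing solutions and integrate the linear result along the path.

This step uses the barriers of Fife and McLeod \cite{FM}, with shifts in time as in \cite{MNRR,Z1}, and a local criterion for $u_t\ge0$. Earlier results on eventual monotonicity in time include \cite{GH,Roq}.

\subsection{Organization of the paper}

Section~\ref{s.behind} contains the estimates at and behind the front, and the barriers. In Section~\ref{s.linear}, we prove \eqref{e.steep} and treat the linearized problem. Theorems~\ref{t.main} and~\ref{t.stab} are proved in Section~\ref{s.proofs}. The criterion for monotonicity in time is proved in Appendix~\ref{s.app}.

\section{The solution at and behind the front}\label{s.behind}

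We extend $f$ by $f(z,u)=-\gamma(u-1)$ for $u>1$. Solutions are locally in $W^{2,1}_p$ for all $p<\infty$ after the initial time, and differential inequalities hold almost everywhere. Constants with a numerical subscript, as well as $\kappa$, $B$ and $H$, depend only on $f$, $\omega$ and $\delta$.

\subsection{Linear estimates}

Let $S_r$ be the heat semigroup of $\Omega$. Its kernel is $G_r(x-x')k_r(y,y')$, where $G_r$ is the Gaussian kernel on $\R$, and $k_r$ lies between two positive constants for $r\ge1$. The fundamental solution of
\be\label{e.lin}
h_t=\Delta h+c(t,z)h,\qquad|c|\le K,
\ee
satisfies
\be\label{e.kernel}
e^{-K(t-s)}S_{t-s}(z,z')\le P(t,z;s,z')\le e^{K(t-s)}S_{t-s}(z,z').
\ee

The difference of two solutions to \eqref{e.rde} solves an equation of the form \eqref{e.lin}. This applies to $u$, to $1-u$, and to the difference quotients of $u$ in time. Parabolic regularity then shows that $u_t$ is H\"older continuous and solves such an equation as well, and that
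\be\label{e.reg}
|u_t(t,z)|+|\nabla u(t,z)|\le C_0\sup\{1-u(t',z'):\ t-1<t'\le t,\ |x'-x|<1\},
\ee
provided $u$ is a solution in the set on the right.

For $0\le h\le1$, $1\le r\le R$ and $|x-x'|\le R$, we have
\be\label{e.holder}
S_rh(z')\le C_R\big(S_1h(z)\big)^{1/(2R)}
\qquad\text{and}\qquad S_1h(z)\le C_RS_rh(z).
\ee
The first bound is a version of the same-time Harnack inequality of \cite{BHR}. It follows from H\"older's inequality, since for $\vartheta=1/(2R)<1/r$ the function $G_r(x'-\cdot)G_1(x-\cdot)^{-\vartheta}$ has Gaussian decay. The second follows from $G_1\le\sqrt r\,G_r$ and holds for all $h\ge0$.

\subsection{Invasion and non-degeneracy}

\begin{lem}\label{l.behind}
There are $\delta_1\in(0,\delta_0/2]$ and $\kappa\in(0,\gamma/2]$ such that, for $\delta\in(0,\delta_1]$, the following holds for every solution $u$ defined for $t\ge0$, with constants $C_R$ and $c_1>0$ independent of $u$.

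\noindent(i) If $t\ge1$ and $u(t,z)\ge1-\delta$, then
\[
\big(1-u+|u_t|+|\nabla u|\big)(t+s,z')\le C_Re^{-\kappa s}\qquad\text{for }s\ge0,\ |x'-x|\le R .
\]
(ii) If $t\ge2$ and $1-\delta\le u(t,z)\le1-\delta/2$, then
\[
u_t(t,z)\ge2c_1-e^KS_1\big[(u_t)_-(t-1,\cdot)\big](z).
\]
\end{lem}

\noindent{\bf Proof.} Applying \eqref{e.kernel} and \eqref{e.holder} to $h=1-u(t-1,\cdot)$, we see that $u(t,z')\ge1-\delta_0$ for $|x'-x|\le R_0$, if $\delta_1$ is small. Let $s\ge2t_0$. By \eqref{H3}, we have $u\ge1-\delta_0$ in the box
\[
t+s/2\le t'\le t+s,\qquad|x'-x|\le c_0s/2 .
\]
By \eqref{H2}, $1-u$ is a subsolution to $h_t=\Delta h-\gamma h$ there. Hence, in the box,
\be\label{e.cosh}
1-u(t',z')\le e^{-\gamma(t'-t-s/2)}+\frac{\cosh(\sqrt\gamma\,(x'-x))}{\cosh(\sqrt\gamma\,c_0s/2)} .
\ee
Together with \eqref{e.reg}, this gives (i) with $\kappa=\min(\gamma,\sqrt\gamma\,c_0)/2$.

For (ii), part (i) provides a constant $s_1$ such that $u(t+s_1,z)\ge1-\delta/4$. Let $h=(u_t)_+(t-1,\cdot)$, so that $h\le C_0$. By \eqref{e.kernel} and \eqref{e.holder},
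\[
\frac\delta4\le\int_0^{s_1}u_t(t+s,z)\,ds\le C\big(S_1h(z)\big)^{1/(2+2s_1)} .
\]
Thus $e^{-K}S_1h(z)\ge2c_1$ for some $c_1>0$, and (ii) follows from \eqref{e.kernel}.~$\Box$

\begin{defn}
A solution $U$, defined for $t\ge t_-$, is \emph{monotone} if it is invading, is non-decreasing in $t$, and tends to $0$ as $x\to+\infty$ for each $t$.
\end{defn}

A monotone solution is not stationary, so $U_t>0$ for $t>t_-$. For large $x$, its arrival time $T(z)$ is the unique time at which $U(t,z)=1-\delta$, and $T(z)\to\infty$ as $x\to+\infty$. Since $U_t>0$, the function $f(z,\cdot)$ is differentiable at $U(t,z)$ for almost every $(t,z)$, and $U_t$ solves the linearized equation
\be\label{e.linU}
\psi_t=\Delta\psi+f_u(z,U)\psi .
\ee

\begin{lem}\label{l.front}
Let $U$ be monotone and $M,R>0$. There are $c_M,C_R>0$ such that, for large $x$,
\[
U_t(t,z)\ge c_M\quad\text{if }|t-T(z)|\le M,\qquad\qquad|T(z)-T(z')|\le C_R\quad\text{if }|x-x'|\le R .
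\]
\end{lem}

\noindent{\bf Proof.} Lemma~\ref{l.behind}(ii) gives $U_t(T(z),z)\ge2c_1$. This bound passes to earlier times by \eqref{e.kernel} and the first inequality in \eqref{e.holder}, and to later times by \eqref{e.kernel} and the second. The estimate on $T$ follows from Lemma~\ref{l.behind}(i).~$\Box$

\subsection{The barriers}

Fix a smooth non-decreasing function $\chi$ that vanishes for $u\le1-\delta$ and equals $1$ for $u\ge1-\delta/2$. Given a time $s$, a number $\eps>0$ and a function $w$, set, for $t\ge s$,
\be\label{e.bar}
\begin{gathered}
b(t)=\eps e^{-\kappa(t-s)},\qquad\sigma(t)=B(\eps-b(t)),\\
w^\pm(t,z)=w(t\pm\sigma(t),z)\pm b(t)\chi\big(w(t\pm\sigma(t),z)\big).
\end{gathered}
\ee
The additive correction vanishes ahead of the front, so the behavior of $f$ for small $u$ plays no role. We write $N[w]=w_t-\Delta w-f(z,w)$.

\begin{lem}\label{l.bar}
There are $B,\eps_0>0$ with the following property. Let $0<\eps\le\eps_0$, and let $w$ satisfy $0\le w\le1$ and $|\nabla w|\le C_0+1$ for $t\ge s$. Assume that, for $t\ge s$:

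\noindent(a) where $w\le1-\delta/2$, we have $N[w]=0$ and $w_t\ge c_1\one(w\ge1-\delta)$;

\noindent(b) where $w>1-\delta/2$, we have $B\kappa w_t\ge-\gamma/4$ and $|N[w]|\le\frac\gamma4\eps e^{-\kappa(t-s+1)}$.

\noindent Then $N[w^-]\le0\le N[w^+]$ for $t\ge s$.

In particular, this applies to a monotone solution $U$ if $s\ge t_-+2$. In that case,
\be\label{e.Phi}
\Phi=e^{-\kappa(t-s)}\chi(U)+B\big(1-e^{-\kappa(t-s)}\big)U_t
\ee
is a supersolution to \eqref{e.linU} for $t\ge s$.
\end{lem}

\noindent{\bf Proof.} We have $\sigma'=B\kappa b$. With $w$ and its derivatives evaluated at time $t\pm\sigma(t)$,
\[
\begin{aligned}
\pm N[w^\pm]={}&(1\pm b\chi')\big(B\kappa b\,w_t\pm N[w]\big)+b\big(\chi'f(z,w)-\chi''|\nabla w|^2\big)\\
&-\kappa b\chi\pm\big(f(z,w)-f(z,w\pm b\chi)\big).
\end{aligned}
\]
If $\eps\le\delta$, the second line is at least $\gamma b\chi/2$, by \eqref{H2} and $\kappa\le\gamma/2$. The second term of the first line vanishes unless $1-\delta\le w\le1-\delta/2$, and is bounded by $C_1b$. Take $B=2C_1/(\kappa c_1)$, and then $\eps_0\le\delta$ so small that
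\[
\eps_0\|\chi'\|_\infty\le1/2,\qquad B\kappa\eps_0\le1/2,\qquad B\eps_0\le1 .
\]
Then $t-\sigma(t)\ge s$ and $\sigma\le1$. Where $w\le1-\delta/2$, the sum is non-negative by (a). Elsewhere $\chi=1$, and by (b) the sum is at least $(-\gamma/4-\gamma/4+\gamma/2)b=0$.

A monotone solution satisfies (a) and (b), by Lemma~\ref{l.behind}(ii). Finally,
\[
(\partial_t-\Delta-f_u)\Phi=e^{-\kappa(t-s)}\big(B\kappa U_t+\chi'f-\chi''|\nabla U|^2-(\kappa+f_u)\chi\big)\ge0,
\]
for the same reasons.~$\Box$

\section{Approximate steepness and the linearized problem}\label{s.linear}

\subsection{The steepness inequality in a cylinder}

\begin{prop}\label{p.steep}
There is $H$, depending only on $K$ and $\omega$, such that the fundamental solution of \eqref{e.lin} satisfies \eqref{e.steep} for all $t\ge s+1$.
\end{prop}

\noindent{\bf Proof.} By \eqref{e.kernel}, there is $C_*$ such that, for all $r$,
\be\label{e.unit}
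C_*^{-1}G_1(x-x')\le P(r+1,z;r,z')\le C_*G_1(x-x').
\ee
Fix $z_1',z_2'$ with $x_1'\le x_2'$, and let $h_i(t,z)=P(t,z;s,z_i')$. Using \eqref{e.unit} on the last unit of time, we get
\be\label{e.section}
h_i(t,x,y)\le C_*^2\,h_i(t,x,\tilde y)\qquad\text{for }t\ge s+1\text{ and }y,\tilde y\in\omega .
\ee
We now double the variables. The function
\[
F(t,z_1,z_2)=C_*^4\,h_1(t,z_1)h_2(t,z_2)-h_2(t,z_1)h_1(t,z_2)
\]
is bounded on bounded subintervals of $[s+1,\infty)$, satisfies the Neumann condition in each variable, and solves
\[
F_t=\Delta_{z_1}F+\Delta_{z_2}F+\big(c(t,z_1)+c(t,z_2)\big)F .
\]
By \eqref{e.section}, $F\ge0$ on $\{x_1=x_2\}$. At $t=s+1$, we have $F\ge0$ on $\{x_1\le x_2\}$, by \eqref{e.unit} and
\[
G_1(x_1-x_2')G_1(x_2-x_1')\le G_1(x_1-x_1')G_1(x_2-x_2').
\]
The maximum principle in $\{x_1<x_2\}$ gives \eqref{e.steep} with $H=C_*^4$.~$\Box$

\subsection{Convergence of the linearized time shift}

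The next proposition is the main step in the proofs of both theorems.

\begin{prop}\label{p.linear}
Let $U$ be a monotone solution, defined for $t\ge0$, and let $\psi$ solve \eqref{e.linU} for $t>0$, with $0\le\psi\le U_t$. Assume that, for each $t>0$, the ratio $\rho=\psi/U_t$ has a limit as $x\to+\infty$ that does not depend on $y$. Then there is $\zeta\in[0,1]$ such that, for every $M$,
\[
\lim_{x\to+\infty}\ \sup_{|t-T(z)|\le M}|\rho(t,z)-\zeta|=0 .
\]
\end{prop}

\noindent{\bf Proof.} Fix $M$. We call $p=(t,z)$ a \emph{front point} if $|t-T(z)|\le M$, and write $p\to\infty$ if $x\to+\infty$. It suffices to show that $\rho(p)$ converges as $p\to\infty$ through front points. The limit is then independent of $M$, since these sets of points are nested.

Let $\phi=U_t$, and let $P$ be the fundamental solution of \eqref{e.linU}. For $p=(t,z)$ and $1\le s<t$, define the probability measure
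\[
\mu_p^s(dz')=\frac{P(t,z;s,z')\,\phi(s,z')}{\phi(t,z)}\,dz' .
\]
For $s<r<t$, we have
\be\label{e.markov}
\rho(p)=\int\rho(s,z')\,\mu_p^s(dz'),\qquad\mu_p^s=\int\mu^s_{(r,z')}\,\mu_p^r(dz').
\ee
We also set
\[
I_p(s)=\int\rho(s,z')^2\mu_p^s(dz'),\qquad D(s,r,z)=\int|\rho(s,z')-\rho(r,z)|\,\mu^s_{(r,z)}(dz').
\]
By \eqref{e.markov} and the Cauchy-Schwarz inequality,
\be\label{e.var}
\Big(\int D(s,r,z')\,\mu_p^r(dz')\Big)^2\le I_p(s)-I_p(r).
\ee
In particular, $I_p(s)\in[0,1]$ is non-increasing in $s$.

\subsubsection*{Step one: ancestors do not lie far behind the front}

Let $r\ge2$. Suppose that, on a section $x=a$, we have $U\ge1-\delta/2$ and $\phi\le\eps e^{-\kappa(t-r)}$ for all $t\ge r$. Let $g$ solve \eqref{e.linU} with $g(r,\cdot)=\phi(r,\cdot)\one(x<a)$, and let $\Phi$ be given by \eqref{e.Phi} with $s=r$. On the section, $g\le\phi\le\eps\Phi$. Hence $g\le\eps\Phi$ for $x\ge a$ and $t\ge r$. At distant front points $q$, we have $\phi(q)\ge c_M$, and therefore
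\[
\limsup_{q\to\infty}\mu_q^r(x'<a)=\limsup_{q\to\infty}\frac{g(q)}{\phi(q)}\le B\eps .
\]
Lemma~\ref{l.behind}(i) lets us use this in two situations. For the section $x=0$ and large $s$,
\be\label{e.kill1}
\limsup_{q\to\infty}\mu_q^s(x'<0)\le Ce^{-\kappa s}.
\ee
For a front point $p=(t,z)$ with $x$ large, and for $\ell$ large depending only on $M$,
\be\label{e.kill2}
\limsup_{q\to\infty}\mu_q^{t+\ell}(x'<x)\le C_Me^{-\kappa\ell}.
\ee

\subsubsection*{Step two: the crossing estimate}

Define
\[
\Gamma_s(z',z'')=|\rho(s,z')-\rho(s,z'')|\,\one(x'>x''),\qquad
J_s(\mu,\nu)=\iint\Gamma_s(z',z'')\,\mu(dz')\nu(dz'').
\]
Let $p=(t,z)$ be a front point with $x$ large and $t\ge s+1$, and put $r=t+\ell$. We have $\phi(p)\ge c_M$ and $\phi(r,z)\le C_0$. Thus, \eqref{e.kernel} and the second bound in \eqref{e.holder} give
\be\label{e.delay}
\mu_p^s\le C_{M,\ell}\,\mu^s_{(r,z)} .
\ee
Take any $\tilde z$ with $\tilde x\ge x$. On the set $\{x'>x''\}$, Proposition~\ref{p.steep} gives
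\[
\mu^s_{(r,z)}(dz')\,\mu^s_{(r,\tilde z)}(dz'')\le H\,\mu^s_{(r,\tilde z)}(dz')\,\mu^s_{(r,z)}(dz'').
\]
On that set, we bound $\Gamma_s$ by
\[
|\rho(s,z')-\rho(r,\tilde z)|+|\rho(s,z'')-\rho(r,\tilde z)| .
\]
We integrate the second term directly, and use \eqref{e.delay} and the exchange inequality for the first. The result is
\[
J_s\big(\mu_p^s,\mu^s_{(r,\tilde z)}\big)\le(1+HC_{M,\ell})\,D(s,r,\tilde z).
\]
For $\tilde x<x$, we only use $J_s\le1$. Integrating against $\mu_q^r(d\tilde z)$, where $q$ is any point later than $r$, and using \eqref{e.markov} and \eqref{e.var}, we obtain
\be\label{e.cross}
J_s(\mu_p^s,\mu_q^s)\le\mu_q^r(\tilde x<x)+(1+HC_{M,\ell})\big(I_q(s)-I_q(r)\big)^{1/2}.
\ee

\subsubsection*{Step three: comparison of two sequences}

Let $p_n,q_n\to\infty$ be front points with $\rho(p_n)\to\alpha$ and $\rho(q_n)\to\beta$. We must show that $\alpha=\beta$.

Let $X$ be the compactification of $\overline\Omega\cap\{x\ge0\}$ by one point, to which we assign $x=+\infty$. By assumption, $\rho(s,\cdot)$ extends continuously to $X$, so $\Gamma_s$ is lower semicontinuous on $X\times X$. Passing to a subsequence, we may assume that, for each integer $s\ge1$, the restrictions of $\mu^s_{p_n}$ and $\mu^s_{q_n}$ to $\{x\ge0\}$ converge weakly on $X$, to $\mu^s$ and $\nu^s$ respectively. We may also assume that $I_{p_n}(s)$ and $I_{q_n}(s)$ converge. The limit $I(s)$ of $I_{q_n}(s)$ is non-increasing, and has a limit $I(\infty)$.

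In \eqref{e.cross}, take $p=p_n$ and $q=q_m$, and use $I_q(r)\ge I_q(\lceil r\rceil)$. Let $m\to\infty$ and then $n\to\infty$. By \eqref{e.kill2} and lower semicontinuity,
\[
J_s(\mu^s,\nu^s)\le C_Me^{-\kappa\ell}+(1+HC_{M,\ell})\big(I(s)-I(\infty)\big)^{1/2}.
\]
Letting $s\to\infty$ and then $\ell\to\infty$ shows that $J_s(\mu^s,\nu^s)\to0$. The two sequences play symmetric roles, so $J_s(\nu^s,\mu^s)\to0$ as well.

It remains to consider the set $\{x'=x''\}$. At the point at infinity, the two values of $\rho(s,\cdot)$ coincide. We claim that $\nu^s$ gives no mass to any finite section. Indeed, $G_1(x)\le C\int_{-1}^1G_1(x-\xi)\,d\xi$. By \eqref{e.unit}, for $q$ later than $s+1$,
\[
P(q;s,z')\le C\int_{|x''-x'|\le1}P(q;s,z'')\,dz''\le\frac{C\,\phi(q)}{\min_{|x''-x'|\le1}\phi(s,z'')} .
\]
Hence the densities of $\mu_q^s$ are locally bounded, uniformly in $q$, which proves the claim.

By \eqref{e.kill1}, both $\mu^s$ and $\nu^s$ have mass at least $1-Ce^{-\kappa s}$. The first identity in \eqref{e.markov} now gives
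\[
\begin{aligned}
|\alpha-\beta|&\le\iint|\rho(s,z')-\rho(s,z'')|\,\mu^s(dz')\nu^s(dz'')+Ce^{-\kappa s}\\
&=J_s(\mu^s,\nu^s)+J_s(\nu^s,\mu^s)+Ce^{-\kappa s}.
\end{aligned}
\]
The right side tends to zero as $s\to\infty$.~$\Box$

\section{The asymptotic phase: proofs of Theorems~\ref{t.main} and~\ref{t.stab}}\label{s.proofs}

\subsection{The setup}

Let $U$ be a monotone solution, defined for $t\ge t_-$. We write $u\sim U$ at a time $s>t_-$ if, for each small $\eta>0$,
\[
U(s-\eta,z)\le u(s,z)\le U(s+\eta,z)\qquad\text{for all large }x .
\]
Both theorems follow from the next statement.

\begin{prop}\label{p.master}
Let $u$ be an invading solution with $u(0,z)\to0$ as $x\to+\infty$, and with $u\sim U$ at some time. Assume that there are $s_0\ge t_-+2$ and $a\in\R$ such that
\be\label{e.low}
u(t,z)\ge U(s_0,z)\qquad\text{for }x\ge a\text{ and all large }t .
\ee
Then \eqref{e.arr} and \eqref{e.prof} hold with $v=U$. Moreover, $u$ has no terrace if and only if $U$ has none. This is always so when $f$ is monostable, and it implies \eqref{e.unif}.
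\end{prop}

We first explain how to apply it.

\subsubsection*{Proof of Theorem~\ref{t.main}}

We need the following lemma, whose proof is postponed to Appendix~\ref{s.app}. Here $\cB(z,r)$ is the ball in $\overline\Omega$ for the intrinsic distance. We say that $u$ is \emph{$\lambda$-ordered} in a space-time cylinder if $u(t',z)\ge u(t'',z)$ whenever both points lie in the cylinder and $t'-t''\ge\lambda$.

\begin{lem}\label{l.mono}
For each $\lambda_0>0$, there is $\Lambda>0$ such that any solution to \eqref{e.rde} in $[t-\Lambda,t]\times\cB(z,\Lambda)$ that is $\lambda_0$-ordered there satisfies $u_t(t,z)\ge0$.
\end{lem}

Let $U$ be the solution starting from $(1-\delta_0)\one(x\le0)$. By \eqref{H3} and the barrier in \eqref{e.cosh}, it is invading. Also, \eqref{H3} gives $U(t,\cdot)\ge U(0,\cdot)$ for $t\ge\lambda_0:=\max(t_0,R_0/c_0)$. Thus, $U$ is $\lambda_0$-ordered everywhere. By Lemma~\ref{l.mono}, it is monotone for $t\ge t_-:=\Lambda$.

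We check the assumptions of Proposition~\ref{p.master}. By \eqref{e.kernel}, for each $t>0$, both $\log u(t,z)$ and $\log U(t,z)$ equal $-x^2/(4t)+O(x)$ as $x\to+\infty$. Hence $u\sim U$ at every time $t>t_-$. Next, let $s_0=t_-+2$. For $0\le t\le s_0$ and all large $r$, we have
\[
U(t,z)\le1-\delta_0e^{-Ks_0}\le u(t+r,z)\qquad\text{on the section }x=1 .
\]
Since $U(0,z)=0$ for $x\ge1$, comparison in this half-cylinder gives \eqref{e.low} with $a=1$.

The proposition therefore applies to both $u$ and $v$, and yields shifts $\tau_u$ and $\tau_v$ relative to $U$. The theorem follows with $\tau=\tau_u-\tau_v$.~$\Box$

\subsubsection*{Proof of Theorem~\ref{t.stab}}

We use the fact that the relation $\sim$ is preserved in time.

\begin{lem}\label{l.tail}
If $u\sim U$ at a time $s$, then $u\sim U$ at every later time.
\end{lem}

\noindent{\bf Proof.} Suppose that $u(s,z)\le U(s+\eta,z)$ for $x\ge L$, and fix $r>0$. By \eqref{e.kernel}, for large $x$,
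\[
u(s+r,z)-U(s+r+\eta,z)\le e^{Kr}S_r\one(x'<L)\le Ce^{-(x-L)^2/(4r)} .
\]
On the other hand, since $U_t>0$,
\[
U(s+r+2\eta,z)-U(s+r+\eta,z)\ge cS_r\one(L+1<x'<L+2)\ge ce^{-(x-L-1)^2/(4r)} .
\]
Thus, $u(s+r,z)\le U(s+r+2\eta,z)$ for large $x$. The lower bound is proved in the same way.~$\Box$

\medskip
In the setting of Theorem~\ref{t.stab}, the solution $U$ is monotone for any choice of $t_-$, and $u\sim U$ at time $0$. By Lemma~\ref{l.tail}, there is $a$ such that $u(1,z)\ge U(0,z)$ for $x\ge a$. On the section $x=a$, the invading solution $u$ has a positive lower bound for $t\ge1$. Choose $s_0\le0$ so that $U(s_0,\cdot)$ lies below this bound on the section. As $U(s_0,\cdot)$ is a stationary subsolution, \eqref{e.low} holds for all $t\ge1$. We conclude by Proposition~\ref{p.master}, with $t_-=s_0-2$.~$\Box$

\medskip
The rest of this section is the proof of Proposition~\ref{p.master}. We write $T(z)$ for the arrival time of $U$. By Lemma~\ref{l.behind}(i), both $1-u$ and $1-U$, with their first derivatives, are $O(e^{-\kappa t})$ on bounded sets.

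\subsection{The first step: monotonicity of $u$ at and ahead of the front}

We first trap $u$ between two time shifts of $U$. Take a time $s\ge s_0$ at which $u\sim U$, and increase $a$ so that $u(s,\cdot)\le U(s+1,\cdot)$ for $x\ge a$. Let $U^+$ be the barrier \eqref{e.bar} with $\eps=\eps_0$, started at a time $s'\ge s+1$. If $s'$ is large, then $U^+\ge1$ on the section $x=a$ for all $t\ge s'$. Hence
\[
u(t-s'+s,z)\le U^+(t,z)\qquad\text{for }t\ge s',\ x\ge a .
\]

Next, let $U^-$ be the barrier with $\eps=\eps_0$, started at $s_0$. On the section $x=a$, we have $U<1$ at all times and $\chi(U)=1$ at large times. Thus, $U^-\le1-ce^{-\kappa t}$ there for all $t\ge s_0$, with some $c>0$. If $r$ is large, then $U^-(t,z)\le u(t+r,z)$ on the section. By \eqref{e.low}, the same holds at $t=s_0$ for $x\ge a$. Hence
\[
U^-(t,z)\le u(t+r,z)\qquad\text{for }t\ge s_0,\ x\ge a .
\]

It follows that there are $A'$ and $t_*$ such that, for $t\ge t_*$ and large $x$,
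\[
U(t-A',z)-E(t,z)\le u(t,z)\le U(t+A',z)+E(t,z),\qquad E=Ce^{-\kappa t}\one(t\ge T(z)-A').
\]
In a window $T(z)-A'\le t\le T(z)+M$, the error $E$ tends to zero as $x\to+\infty$, while $U_t$ is bounded below by Lemma~\ref{l.front}. One more unit of time shift therefore absorbs the error. With $A=A'+1$, for every $M$ there is $L_M$ such that
\be\label{e.trap}
U(t-A,z)\le u(t,z)\le U(t+A,z)\qquad\text{for }t_*\le t\le T(z)+M,\ x\ge L_M .
\ee
It is important that $A$ does not depend on $M$. As $u(t,z)\to0$ when $x\to+\infty$, uniformly for $t\le t_*$, we deduce that
\be\label{e.TT}
|T_u(z)-T(z)|\le A\qquad\text{for large }x .
\ee
By Lemma~\ref{l.behind}(i), for large $x$,
\be\label{e.deep}
1-u(t,z)+|u_t(t,z)|\le Ce^{-\kappa(t-T(z))}\qquad\text{for }t\ge T(z)+A .
\ee

In the region of \eqref{e.trap}, the solution $u$ is $2A$-ordered. Lemma~\ref{l.mono} and the bound on the increments of $T$ in Lemma~\ref{l.front} show that, after increasing $L_M$,
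\[
u_t(t,z)\ge0\qquad\text{for }t_*+\Lambda\le t\le T(z)+M,\ x\ge L_M .
\]
For large $t$, the rest of $\{x\ge0\}$ consists of points with $t>T(z)+M$, where \eqref{e.deep} applies, and of a bounded set, where $u\to1$ and $u_t\to0$. Since $M$ is arbitrary,
\be\label{e.almost1}
\lim_{t\to\infty}\ \sup_{x\ge0}\,(u_t)_-(t,z)=0,
\ee
and $u_t\ge0$ on $\{x\ge0,\ u\le1-\delta/2\}$ for large $t$. This last set moves to $x=+\infty$ as $t\to\infty$. Hence, by \eqref{e.almost1}, the last term in Lemma~\ref{l.behind}(ii) tends to zero on it. We conclude that, for large $t$,
\be\label{e.almost2}
u_t\ge c_1\one(u\ge1-\delta)\qquad\text{on }\{x\ge0,\ u\le1-\delta/2\}.
\ee

\subsection{The second step: approximation by a monotone solution}

\begin{lem}\label{l.approx}
Let $0<\eps\le\eps_0$. For every sufficiently large $s$, there is a monotone solution $W$, defined for $t\ge s$, such that
\be\label{e.approx}
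|W(t,z)-u(t,z)|\le C_2\eps\qquad\text{for }t\ge s,\ x\ge1 .
\ee
In addition, $W\sim U$ and $\sup_zW(t,z)<1$ at each time $t\ge s$, and $W\to1$ as $t\to\infty$, uniformly on each half-cylinder $\{x\le L\}$.
\end{lem}

\noindent{\bf Proof.} Let $\xi(x)$ be a smooth cutoff, with $\xi=0$ for $x\le0$ and $\xi=1$ for $x\ge1$. Set $w=1-\xi(1-u)$. Then
\[
N[w]=\xi f(z,u)-f(z,w)+\xi''(1-u)-2\xi'u_x
\]
is supported in $\{0\le x\le1\}$ and is $O(e^{-\kappa t})$. By \eqref{e.almost1} and \eqref{e.almost2}, the function $w$ satisfies the assumptions of Lemma~\ref{l.bar} when $s$ is large. Let $W$ solve \eqref{e.rde} for $t\ge s$, with
\[
W(s,\cdot)=w^-(s,\cdot)=w(s,\cdot)-\eps\chi(w(s,\cdot)).
\]
Then $w^-\le W\le w^+$. This gives \eqref{e.approx}, with $C_2=1+BC_0$, and the convergence to $1$.

We have $W(s,\cdot)\le1-\eps$, so $W(t,\cdot)\le1-\eps e^{-K(t-s)}$. Also, $W(s,z)=u(s,z)$ for large $x$. By Lemma~\ref{l.tail}, $W\sim U$ at all times $t\ge s$. In particular, $W$ tends to $0$ as $x\to+\infty$.

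It remains to check that $W$ is non-decreasing in time. We have
\[
\partial_tw^-=(1-b\chi')(1-\sigma')w_t+\kappa b\chi .
\]
Wherever $w_t<0$, we have $\chi=1$. Thus, by \eqref{e.almost1}, $\partial_tw^-\ge0$ for $s\le t\le s+1$, if $s$ is large. It follows that
\[
W(s+h,\cdot)\ge w^-(s+h,\cdot)\ge W(s,\cdot)\qquad\text{for }0\le h\le1,
\]
and the comparison principle finishes the proof.~$\Box$

\subsection{The third step: a path of monotone solutions}

Fix a small $\eps>0$. Lemma~\ref{l.approx} also applies with $U$ in place of $u$. Let $W_1$ and $W_2$ be the approximations of $u$ and $U$, respectively, with the same $s$. By \eqref{e.approx} and Lemma~\ref{l.front}, the arrival time of $W_2$ is within $1$ of $T(z)$ for large $x$. We claim that there is $\tau_\eps$ such that, for every $M$,
\be\label{e.W12}
\lim_{x\to+\infty}\ \sup_{|t-T(z)|\le M}|W_1(t,z)-W_2(t+\tau_\eps,z)|=0 .
\ee

\subsubsection*{Construction of the path}

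Since $W_i\sim U$ and $U_t>0$, for any $s\le t<t'$ we have
\be\label{e.order}
W_1(t,z)<W_2(t',z)\quad\text{and}\quad W_2(t,z)<W_1(t',z)\qquad\text{for large }x .
\ee
Together with the other properties in Lemma~\ref{l.approx}, this allows us to choose $s+1=\theta_0<\theta_*<\theta_1$ with
\[
W_1(\theta_0,\cdot)\le W_2(\theta_*,\cdot)\le W_1(\theta_1,\cdot)\qquad\text{in }\Omega .
\]
For $\theta\in[\theta_0,\theta_1]$, let $V^\theta$ be the solution with the initial condition
\[
V^\theta(0,z)=\max\{W_1(\theta,z),\,W_2(\theta_*,z)\}.
\]
The endpoints of this path are $V^{\theta_0}(t,\cdot)=W_2(\theta_*+t,\cdot)$ and $V^{\theta_1}(t,\cdot)=W_1(\theta_1+t,\cdot)$. For $h\ge0$, the comparison principle gives
\[
V^\theta(h,\cdot)\ge\max\{W_1(\theta+h,\cdot),\,W_2(\theta_*+h,\cdot)\}\ge V^{\theta+h}(0,\cdot)\ge V^\theta(0,\cdot).
\]
Thus, each $V^\theta$ is a monotone solution, and
\be\label{e.path}
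V^\theta(t,\cdot)\le V^{\theta+h}(t,\cdot)\le V^\theta(t+h,\cdot).
\ee
In particular, the arrival times of all the $V^\theta$ are within a bounded distance of $T(z)$, and $V^\theta(t,z)$ is Lipschitz in $\theta$ for $t\ge1$.

\subsubsection*{The derivative along the path}

The sets $\{W_1(\theta,\cdot)=W_2(\theta_*,\cdot)\}$ are disjoint for different $\theta$, so all but countably many have measure zero. Fix $\theta\ne\theta_*$ for which this set is null. The difference quotients $(V^{\theta+h}-V^\theta)/h$ solve equations of the form \eqref{e.lin}. As $h\to0$, their potentials and initial data converge boundedly and almost everywhere. By the Duhamel formula, $\psi=\partial_\theta V^\theta$ exists for all $t>0$ and solves the equation linearized at $V^\theta$, with
\[
\psi(0,z)=\partial_tW_1(\theta,z)\,\one\big(W_1(\theta,z)>W_2(\theta_*,z)\big).
\]
By \eqref{e.path}, $0\le\psi\le\phi:=\partial_tV^\theta$.

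To apply Proposition~\ref{p.linear}, we need the limit of $\psi/\phi$ as $x\to+\infty$. By \eqref{e.order}, there is $L$ such that, for $x>L$, the function $V^\theta(0,\cdot)$ coincides with $W_1(\theta,\cdot)$ if $\theta>\theta_*$, and with $W_2(\theta_*,\cdot)$ if $\theta<\theta_*$. Using the corresponding $W_i$, we extend $V^\theta$ to a solution in $\{t>-1,\ x>L\}$. Thus, $\phi$ is bounded and continuous in $\{t\ge0,\ x\ge L+1\}$, and $\phi(0,\cdot)>0$ there.

Let $j=\one(\theta>\theta_*)$. In $\{x\ge L+1\}$, the function $\psi-j\phi$ solves \eqref{e.lin}, is bounded on bounded time intervals, and vanishes at $t=0$. For fixed $t>0$ and large $x$, we therefore have
\[
|\psi(t,z)-j\phi(t,z)|\le Ce^{-(x-L-1)^2/(4t)} .
\]
On the other hand, by \eqref{e.kernel},
\[
\phi(t,z)\ge cS_t\one(L+2<x'<L+3)\ge ce^{-(x-L-2)^2/(4t)} .
\]
Hence $\psi/\phi\to j$ as $x\to+\infty$. Proposition~\ref{p.linear} now gives, for almost every $\theta$, a number $\zeta(\theta)\in[0,1]$ such that, for every $M$,
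\be\label{e.deriv}
\lim_{x\to+\infty}\ \sup_{|t-T(z)|\le M}\big|\partial_\theta V^\theta(t,z)-\zeta(\theta)\,\partial_tV^\theta(t,z)\big|=0 .
\ee

\subsubsection*{Integration along the path}

The function $\zeta$ is measurable, being a pointwise limit of measurable functions. Let $Z(\theta)=\int_{\theta_0}^\theta\zeta$. For $t\ge1$, the derivative $\partial_tV^\theta(t,z)$ is continuous in $(\theta,t)$, by parabolic regularity. The chain rule therefore applies for almost every $\theta$, and gives, for large $t$,
\[
V^{\theta_1}(t-Z(\theta_1),z)-V^{\theta_0}(t,z)=\int_{\theta_0}^{\theta_1}\big(\partial_\theta V^\theta-\zeta(\theta)\partial_tV^\theta\big)(t-Z(\theta),z)\,d\theta .
\]
The integrand is bounded by $C_0$. By \eqref{e.deriv}, it tends to zero for almost every $\theta$, along any sequence with $x\to+\infty$ and $t-T(z)$ bounded. Dominated convergence proves \eqref{e.W12}, with $\tau_\eps=\theta_*-\theta_1+Z(\theta_1)$.

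\subsection{Conclusion of the proof of Proposition~\ref{p.master}}

Combining \eqref{e.approx} and \eqref{e.W12}, we find that, for every $M$,
\be\label{e.eps}
\limsup_{x\to+\infty}\ \sup_{|t-T(z)|\le M}|u(t,z)-U(t+\tau_\eps,z)|\le2C_2\eps .
\ee
Use this for two values $\eps$ and $\eps'$, at the time $t=T(z)-\tau_\eps$. Lemma~\ref{l.front}, with $M=1$, gives
\[
c\min(1,|\tau_\eps-\tau_{\eps'}|)\le2C_2(\eps+\eps').
\]
Hence $\tau_\eps$ converges to some $\tau$ as $\eps\to0$. Since $U_t$ is bounded, \eqref{e.eps} holds with $\tau$ in place of $\tau_\eps$ and with zero on the right.

For $t\ge T(z)+M$ with $M$ large, both $u(t,z)$ and $U(t+\tau,z)$ are within $Ce^{-\kappa M}$ of $1$. In view of \eqref{e.TT}, this proves \eqref{e.prof}. Taking $t=T_u(z)$, we see that $U(T_u(z)+\tau,z)\to1-\delta$. By \eqref{e.TT} and Lemma~\ref{l.front}, it follows that $T_u(z)+\tau-T(z)\to0$, which is \eqref{e.arr}.

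By \eqref{e.trap} and \eqref{e.TT}, property \eqref{e.nt} holds for $u$ if and only if it holds for $U$. Suppose that it does. For $M$ and $x$ large and $t_*\le t\le T(z)-M$, both $u(t,z)$ and $U(t+\tau,z)$ are small. For $t\ge T(z)-M$, we have \eqref{e.prof}. For bounded $x$, both solutions tend to $1$. This proves \eqref{e.unif}.

Finally, let $f$ be monostable, so that $f_0(u)=\inf_zf(z,u)$ is Lipschitz and positive on $(0,1)$. Suppose that $U$ violates \eqref{e.nt}. Then there are $\eta>0$ and points $(t_n,z_n)$ with
\[
x_n\to+\infty,\qquad t_n\le T(z_n)-n,\qquad U(t_n,z_n)\ge\eta .
\]
Necessarily $t_n\to\infty$. By \eqref{e.reg}, along a subsequence, $y_n\to y_*$ and the functions $U(t_n+t,x_n+x,y)$ converge locally uniformly to a Lipschitz function that is non-decreasing in $t$. Let $U_\infty(z)$ be its limit as $t\to\infty$. Then
\be\label{e.contra}
\eta\le U_\infty(0,y_*)\le1-\delta .
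\ee
Integrating \eqref{e.rde} over $\omega$ and passing to the limit, we get, in the sense of distributions,
\[
\frac{d^2}{dx^2}\int_\omega U_\infty(x,y)\,dy+\int_\omega f_0(U_\infty(x,y))\,dy\le0 .
\]
The first integral is a bounded concave function on $\R$, and is thus constant. Therefore $f_0(U_\infty)\equiv0$, which contradicts \eqref{e.contra}.~$\Box$

\appendix

\section{A local criterion for monotonicity in time}\label{s.app}

We prove Lemma~\ref{l.mono} by reducing the lag in the ordering by a fixed factor, and then iterating. We use the Harnack inequality and the H\"older estimate for \eqref{e.lin}; see \cite{Moser}. By flattening and reflection, both hold up to the Neumann boundary. Their constants are uniform over parabolic cylinders of radius at most $3\sqrt{\lambda_0}$.

We claim that there is $\eps\in(0,1/2)$ with the following property. If $\lambda\le\lambda_0$ and $u$ is a $\lambda$-ordered solution in $[t-7\lambda,t]\times\cB(z,3\sqrt\lambda)$, then
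\be\label{e.improve}
u(t',z)\le u(t,z)\qquad\text{for }t-\lambda\le t'\le t-(1-\eps)\lambda .
\ee
To see this, let $D_\sigma(r,\cdot)=u(r,\cdot)-u(r-\sigma,\cdot)$ and $d=D_\lambda(t,z)$. Each $D_\sigma$ solves an equation of the form \eqref{e.lin}. Since $D_\lambda\ge0$, the Harnack inequality gives
\[
D_\lambda\le Cd\qquad\text{in }[t-5\lambda,t-\lambda/2]\times\cB(z,2\sqrt\lambda).
\]
Let $\lambda\le\sigma\le2\lambda$ and $t-2\lambda\le r\le t-\lambda/2$. In $\cB(z,2\sqrt\lambda)$, the ordering implies
\[
0\le D_\sigma(r,\cdot)\le D_{3\lambda}(r,\cdot)=D_\lambda(r,\cdot)+D_\lambda(r-\lambda,\cdot)+D_\lambda(r-2\lambda,\cdot)\le3Cd .
\]
By the H\"older estimate, there is $\vartheta\in(0,1)$ such that, for $t'$ as in \eqref{e.improve},
\[
|D_\sigma(t',z)-D_\sigma(t-\lambda,z)|\le C\eps^\vartheta d .
\]
Averaging over $\sigma$, we find
\[
\begin{aligned}
u(t',z)-u(t-\lambda,z)&=\frac1\lambda\int_\lambda^{2\lambda}\big(D_\sigma(t',z)-D_\sigma(t-\lambda,z)\big)\,d\sigma+\frac1\lambda\int_{t-\lambda}^{t'}D_\lambda(r-\lambda,z)\,dr\\
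&\le C(\eps^\vartheta+\eps)\,d .
\end{aligned}
\]
For small $\eps$, the right side is at most $d=u(t,z)-u(t-\lambda,z)$. This proves \eqref{e.improve}.

Now set
\[
\lambda_k=(1-\eps)^k\lambda_0,\qquad\Lambda_k=1+\sum_{i\ge k}\big(7\lambda_i+3\sqrt{\lambda_i}\big),\qquad\Lambda=\Lambda_0<\infty .
\]
Suppose that $u$ is $\lambda_k$-ordered in $[t-\Lambda_k,t]\times\cB(z,\Lambda_k)$. Applying \eqref{e.improve} at each point of $[t-\Lambda_{k+1},t]\times\cB(z,\Lambda_{k+1})$ shows that $u$ is $\lambda_{k+1}$-ordered in this smaller cylinder. Since $\lambda_k\to0$, the function $u(\cdot,z)$ is non-decreasing on $[t-1,t]$. Thus $u_t(t,z)\ge0$.~$\Box$

\end{document}
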